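\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thmintro}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{dfn}[prop]{Definition}

\newcommand{\R}{\mathcal R}
\newcommand{\cals}{\mathcal S}
\newcommand{\call}{\mathcal L}
\newcommand{\calz}{\mathcal Z}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{^{-1}}
\newcommand{\form}[1]{\langle #1\rangle}
\newcommand{\bp}{\mathbf p}
\DeclareMathOperator{\tow}{tow}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{CAT(0) groups without rational actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there is an infinite CAT(0) group $G$, with a finite 2-dimensional classifying space, such that every homomorphism from $G$ to the rational group of Grigorchuk, Nekrashevych and Sushchanskii is trivial. In contrast, all hyperbolic groups embed in the rational group. Moreover, $G$ has no non-trivial homomorphism to an asynchronously automatic group or to a Cayley automatic group.
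\end{abstract}

{\small\tableofcontents}

\section{Introduction}

A homeomorphism of the Cantor set $\{0,1\}^{\mathbb N}$ is \emph{rational} if it is computed by a finite-state transducer, which reads one digit at a time and writes a finite (possibly empty) word at each step. These homeomorphisms form the \emph{rational group} $\R$ \cite{GNS}. To embed a group in $\R$ is to describe it by finite automata, in a very permissive sense: $\R$ contains all automaton groups, the groups $GL_n(\mathbb Z)$, Thompson's group $V$, and the Brin-Thompson groups $nV$ (see \cite{GNS,BB,BBM}).

Negative curvature provides such descriptions. Belk, Bleak and Matucci proved that every hyperbolic group embeds in $\R$ \cite{BBM}, and this was the basis for the proof of the Boone-Higman conjecture for hyperbolic groups \cite{BBMZ}. The embedding was recently extended to continuous automatic groups, which include the virtually torsion-free cocompactly cubulated groups \cite{Cont}.

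This leaves the problem of deciding whether all CAT(0) groups embed in $\R$. We show that they do not.

\begin{thmintro}\label{thm_rat}
There is an infinite CAT(0) group $G$, with a finite 2-dimensional classifying space, such that every homomorphism $G\to\R$ is trivial.
\end{thmintro}

Automatic structures are an older way of describing groups by automata \cite{Ep}, and their relation with CAT(0) geometry has a long history, recalled in \cite{LM}. Leary and Minasyan constructed CAT(0) groups which are not biautomatic \cite{LM}, and Valiunas showed that their examples do not embed in biautomatic groups \cite{Val}. These arguments are specific to two-sided structures. Much less is known about subgroups of automatic groups, which need not even be asynchronously automatic \cite{BBMS}. The same is true of the Cayley automatic groups of \cite{KKM}, which include the Heisenberg group and the solvable Baumslag-Solitar groups.

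\begin{thmintro}\label{thm_aut}
The group $G$ of Theorem \ref{thm_rat} may be chosen so that every homomorphism from $G$ to an asynchronously automatic group, or to a Cayley automatic group, is trivial. In particular, $G$ is not a subgroup of an automatic group.
\end{thmintro}

We use only two features of the target groups. They can be listed together with solutions to their word problems, and each word problem can be solved in elementary time. We call such a family of groups \emph{tame} (Definition \ref{dfn_tame}). Theorems \ref{thm_rat} and \ref{thm_aut} are special cases of the following statement.

\begin{thmintro}\label{thm_tame}
Given a tame family $(H_i)$, there is an infinite CAT(0) group, with a finite 2-dimensional classifying space, which has no non-trivial homomorphism to any $H_i$.
\end{thmintro}

A CAT(0) group has quadratic Dehn function, so its own word problem can be solved in elementary time. The obstruction comes instead from other groups, which no algorithm can tell apart from CAT(0) groups. Fix a finitely presented monoid $\cals$ with unsolvable word problem, as provided by the theorem of Markov and Post.

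\begin{thmintro}\label{thm_dich}
Given words $u,v$ in the generators of $\cals$, one can compute a finite presentation of a group $G_{u,v}$, and a word representing an element $g\ne1$ of this group. The group $G_{u,v}$ has a finite 2-dimensional classifying space, and:
\begin{enumerate}
\item if $u\ne v$ in $\cals$, then $G_{u,v}$ is a CAT(0) group;
\item if $u=v$ in $\cals$, then $g$ is killed by every homomorphism from $G_{u,v}$ to a finitely generated group with elementary word problem.
\end{enumerate}
\end{thmintro}

The main piece of $G_{u,v}$ is a multiple HNN extension of a free group $F$. Its stable letters rewrite words of $F$, and these words contain counters. A derivation of $u=v$ allows one to increment a counter. After many increments the counter overflows and the word gets longer. This produces extreme distortion, which we use to encode long computations by short words.

If $u\ne v$, the stable letters preserve a length function on $F$, in which the $k$-th digit of a counter has a weight exponentially small in $k$. We realize this function by an action of $F$ on infinite-dimensional hyperbolic space, perturbing the embedding of a tree studied by Burger, Iozzi and Monod \cite{BIM}. As in the work of Monod and Py \cite{MP}, convex hulls of orbits are proper and cocompact (see also \cite{Xu}). They are then glued together to form a CAT(0) space.

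Lebedeva and Petrunin \cite{LP} have shown by a different method that the embeddability of a finite metric space in a CAT(0) space may also depend on the non-triviality of a word. Our simulation of computations by commutators follows Barrington \cite{Bar} and Ben-Or and Cleve \cite{BC}; see \cite{WW} for its use in automaton groups.

Our argument is indirect, and we do not exhibit a presentation of $G$. Also, dimension 2 refers to the classifying space. The CAT(0) space is proper, but we do not claim that it is finite-dimensional.

After the preliminaries, Section \ref{sec_tame} defines tame families and reduces Theorems \ref{thm_rat} and \ref{thm_aut} to Theorem \ref{thm_tame}. Sections \ref{sec_ker}, \ref{sec_count} and \ref{sec_prog} are independent of each other; they supply the geometry, the counters, and the computations. The groups $G_{u,v}$ are defined in Section \ref{sec_constr}. We prove Theorem \ref{thm_dich} in Section \ref{sec_dich}, and Theorem \ref{thm_tame} in Section \ref{sec_final}.

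\section{Preliminaries}

We write $F(Y)$ for the free group on a set $Y$, and $|g|$ for word length. A word is \emph{positive} if it involves no inverse of a generator. The standard basis of $\FF^d$ is $e_1,\dots,e_d$, and $\omega_j$ is the $j$-th coordinate of $\omega\in\FF^d$.

A decision problem is \emph{elementary} if it can be solved in time bounded by a tower of exponentials of fixed height. We set $\tow(0)=1$ and $\tow(n+1)=2^{\tow(n)}$.

A group is \emph{2-dimensional} if it has a finite classifying space of dimension at most 2. Such a group is torsion-free. The fundamental group of a finite graph of 2-dimensional groups, with finitely generated free edge groups, is 2-dimensional.

An action is \emph{geometric} if it is isometric, proper and cocompact. A \emph{CAT(0) group} is a group acting geometrically on a proper CAT(0) space. We use the standard gluing construction \cite[II.11.18 and II.11.21]{BH}.

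\begin{prop}\label{prop_glue}
Consider a finite graph of groups in which every vertex group and every edge group acts geometrically on a proper CAT(0) space. Suppose that each inclusion of an edge group into a vertex group is realized by an equivariant isometric embedding. Fix $\ell>0$, and form the tree of spaces in which the vertex spaces are joined by the products of the edge spaces with $[0,\ell]$.

This is a proper CAT(0) space, on which the fundamental group acts geometrically. The vertex spaces are convex, and the projection to the Bass-Serre tree, with edges of length $\ell$, is 1-Lipschitz.
\end{prop}

\section{Tame families}\label{sec_tame}

\begin{dfn}\label{dfn_tame}
Let $(H_i)_{i\in\mathbb N}$ be groups with finite generating sets, the number of generators being computable from $i$. The family is \emph{tame} if:
\begin{enumerate}
\item there is an algorithm which, given $i$ and a word in the generators of $H_i$, decides whether the word is trivial;
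\item each $H_i$ has elementary word problem.
\end{enumerate}
\end{dfn}

The union of two tame families is tame. Theorems \ref{thm_rat} and \ref{thm_aut} therefore follow from Theorem \ref{thm_tame} and the next two lemmas.

\subsection{The rational group}

\begin{lem}
There is a tame family containing every finitely generated subgroup of $\R$.
\end{lem}

\begin{proof}
We only consider transducers whose output on every infinite input is infinite. This means that no accessible cycle has empty output, which is decidable. When transducers are composed, the numbers of states and the bounds on the output lengths are multiplied. Thus a word of length $n$ in a fixed finite set of transducers is computed by a transducer of size $2^{O(n)}$.

Suppose that a transducer computes the identity. Its output on a finite word $w$ is a prefix of $w$, and the remaining suffix $r_q$ only depends on the state $q$ reached. The word $r_q$ is empty for the initial state, and $r_qx=yr_{q'}$ whenever an accessible transition from $q$ to $q'$ reads $x$ and writes $y$. Conversely, the existence of such words implies that the transducer computes the identity. The $r_q$ are determined along a spanning tree, so this is a polynomial-time test.

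We can therefore list the finite sets of transducers in which every member has an inverse, and solve the word problem of each resulting group in exponential time.
\end{proof}

\subsection{Automatic structures}

A relation between finite words is \emph{rational} if it is recognized by a finite automaton whose edges are labelled by pairs of words. The domain and range of a rational relation are effectively regular, and rational relations are composed by a product construction \cite{Ber}. One can decide in polynomial time whether a rational relation is the graph of a partial function \cite{BCPS}.

\begin{lem}
There is a tame family containing all Cayley automatic groups and all asynchronously automatic groups.
\end{lem}

\begin{proof}
By the facts just recalled, one can decide whether a rational relation is the graph of a permutation of a given regular language $L$. Such a permutation is trivial if and only if its union with the diagonal of $L$ is a function. A product of $n$ generators is recognized by an automaton of size $2^{O(n)}$. So the groups generated by finitely many rational permutations of a regular language form a tame family.

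By definition, a Cayley automatic group is in bijection with a regular language, in such a way that right multiplication by each generator is (synchronously) rational. An asynchronously automatic group has an asynchronous automatic structure with unique representatives \cite[Section 7.3]{Ep}, and its multipliers are rational permutations. Both kinds of groups thus belong to the family.
\end{proof}

\section{Free groups acting on hyperbolic space}\label{sec_ker}

Let $F$ be a free group with a basis of $r$ elements, and let $T$ be its Cayley tree. A \emph{weight of type $(C,\rho)$} is a function $c:F\setminus\{1\}\to\mathbb R$ with $c(g\m)=c(g)$ and $|c(g)|\le C\rho^{|g|}$. For a reduced word $g=x_1\cdots x_n$, and for $\eps\ge0$ and $x,y\in F$, set
\[
P(g)=\sum_{1\le i\le j\le n}c(x_i\cdots x_j),\qquad
\kappa(x,y)=2^{|x\m y|}\,e^{\eps P(x\m y)}.
\]

\begin{prop}\label{prop_ker}
Suppose $3\rho\sqrt{2r}<1$. There is $\eps_0>0$, depending only on $r,C,\rho$, such that the following holds for every weight of type $(C,\rho)$ and every $\eps\le\eps_0$. Each finitely generated subgroup $A\subset F$ acts geometrically on a proper CAT(0) space $X_A$, and:
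\begin{enumerate}
\item $X_A$ is a closed convex $A$-invariant subset of $X_F$. All these subsets contain a base point $o$, and $\cosh d(xo,yo)=\kappa(x,y)$ for $x,y\in F$.
\item Let $(F',\kappa')$ be a second pair as above. An isomorphism $\theta:A\to A'\subset F'$ satisfying $\kappa'(1,\theta(g))=\kappa(1,g)$ for all $g\in A$ is realized by an equivariant isometry $X_A\to X_{A'}$ preserving base points.
\item If $c=0$, the action of $F$ extends to $\mathrm{Aut}(T)$, and $x\mapsto xo$ is equivariant.
\end{enumerate}
\end{prop}

When $c=0$ we may take $\rho$ arbitrarily small, so there is no restriction on $r$.

\begin{proof}
Write $c(x,y)=c(x\m y)$ and $P(x,y)=P(x\m y)$. We take $\eps\le1$, and implied constants only depend on $r,C,\rho$. For $x\ne y$, let $s(x,y)$ be the sum of the $c(x,z)$ over the vertices $z\ne x$ of $[x,y]$. The function $s$ is bounded. If $x^*$ is the neighbour of $x$ in $[x,y]$, then for small $\eps$
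\begin{equation}\label{eq_step}
\frac{\kappa(x,y)}{\kappa(x^*,y)}=2e^{\eps s(x,y)}\in[3/2,3].
\end{equation}
If $z\in[x,y]$, then $|P(x,y)-P(x,z)-P(z,y)|\le C\sum_n n\rho^n$. So for small $\eps$
\begin{equation}\label{eq_mult}
\kappa(x,y)\ge\tfrac12\kappa(x,z)\kappa(z,y).
\end{equation}

\paragraph{Step 1: the signature.}
Consider the real vector space with basis $(\xi_x)_{x\in F}$ and bilinear form $\form{\xi_x,\xi_y}=\kappa(x,y)$. Root $T$ at $1$. For $x\ne1$, with parent $x'$, put
\[
\eta_x=\xi_x-\mu_x\xi_{x'},\qquad \mu_x=\frac{\kappa(1,x)}{\kappa(1,x')}=2e^{\eps s(x,1)}.
\]
The $\eta_x$ form a basis of $\xi_1^\perp$. We claim that
\begin{equation}\label{eq_gram}
\form{\eta_x,\eta_x}=-3+O(\eps),\qquad
\form{\eta_x,\eta_y}=O\bigl(\eps(3\rho)^{d(x,y)}\bigr)\quad(x\ne y).
\end{equation}
The first estimate holds because $\form{\eta_x,\eta_x}=1-2\mu_x\kappa(x,x')+\mu_x^2$. For the second, note that $\kappa(x,y)\le3^{d(x,y)}$ by \eqref{eq_step}.

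If $y$ is a proper ancestor of $x$, then $s(x,1)-s(x,y)=O(\rho^{d(x,y)})$, and
\[
\form{\eta_x,\xi_y}=\kappa(x,y)\bigl(1-e^{\eps(s(x,1)-s(x,y))}\bigr).
\]
Applying this to $y$ and to $y'$ gives the claim in this case.

Otherwise, up to symmetry, neither vertex is an ancestor of the other. Let $i,j\ge1$ be the distances from $x,y$ to their last common ancestor. Then $\sigma=s(x,1)-s(x,y)$ is $O(\rho^i)$, and $\tau=s(y,1)-s(y,x)$ is $O(\rho^j)$. Since $P(x',y')=P(x,y)-s(x,y)-s(y,x)+c(x,y)$, we get
\begin{align*}
\frac{\form{\eta_x,\eta_y}}{\kappa(x,y)}
&=1-e^{\eps\sigma}-e^{\eps\tau}+e^{\eps(\sigma+\tau+c(x,y))}\\
&=(1-e^{\eps\sigma})(1-e^{\eps\tau})+e^{\eps(\sigma+\tau)}(e^{\eps c(x,y)}-1)=O(\eps\rho^{i+j}).
\end{align*}
This proves \eqref{eq_gram}.

Let $q=\sqrt{2r}$. At most $q^{2j}$ vertices are reached from $x$ by taking $i$ steps towards the root and then $j$ steps away from it. Therefore
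\[
\sum_y(3\rho)^{d(x,y)}q^{-|y|}\le q^{-|x|}\sum_{i,j\ge0}(3\rho q)^{i+j}=O(q^{-|x|}).
\]
By the Schur test, the Gram matrix of the $\eta_x$ differs from $-3\,\mathrm{Id}$ by an operator of norm $O(\eps)$ on $\ell^2$. For small $\eps$, the form is thus negative definite on $\xi_1^\perp$.

\paragraph{Step 2: the spaces.}
Complete $\xi_1^\perp$ to a Hilbert space $\mathcal H$, and let
\[
\mathbb H=\{\xi\in\mathbb R\xi_1\oplus\mathcal H:\form{\xi,\xi}=1,\ \form{\xi,\xi_1}>0\},\qquad\cosh d(\xi,\xi')=\form{\xi,\xi'}.
\]
This is a real hyperbolic space, so it is complete and CAT(0). It contains all the $\xi_x$, and we put $o=\xi_1$. The points of $\mathbb H$ which are finite non-negative combinations of the $\xi_a$, for $a\in A$, form a convex set. We define $X_A$ as its closure.

A bijection between subsets of $F$ (or of $F$ and $F'$) which preserves the kernel extends linearly, hence to an isometry between the corresponding closed convex hulls. This defines the actions, and proves Assertions 1, 2 and 3.

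\paragraph{Step 3: properness.}
The map $\pi(\xi)=\xi/\form{\xi,\xi_1}-\xi_1$ is the homeomorphism from $\mathbb H$ to its Klein model, the open unit ball of $\mathcal H$. It sends closed balls centred at $o$ to closed balls of radius less than 1. The vector
\[
\pi(\xi_x)-\pi(\xi_{x'})=\eta_x/\kappa(1,x)
\]
has norm $O((2/3)^{|x|})$. The set of all $\pi(\xi_x)$ is therefore totally bounded, and its closed convex hull in $\mathcal H$ is compact. This hull contains $\pi(X_F)$, so $X_F$ is a proper space. The action is proper because $\kappa(1,x)\ge(3/2)^{|x|}$.

\paragraph{Step 4: cocompactness.}
Let $T_A$ be the subtree spanned by $A$. It lies within bounded distance of $A$, since $A$ is finitely generated. Given a finite non-negative combination $\xi=\sum_{a\in A}t_a\xi_a$ in $\mathbb H$, choose a vertex $z\in T_A$ minimizing
\[
f=\form{\xi,\xi_z}=\sum_at_a\kappa(a,z).
\]
Let $W$ be the contribution to this sum of one component of $T\setminus\{z\}$. If $W>0$, the neighbour of $z$ in that component belongs to $T_A$. Minimality and \eqref{eq_step} give $f\le\frac23W+3(f-W)$, so $W\le\frac67f$. Summing over components and using \eqref{eq_mult}, we get
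\[
1=\form{\xi,\xi}\ge\tfrac12\sum_{z\in[a,b]}t_at_b\,\kappa(a,z)\kappa(z,b)
=\tfrac12\Bigl(f^2-\sum W^2\Bigr)\ge\frac{f^2}{14}.
\]
Thus $\cosh d(\xi,zo)\le4$, and $X_A$ lies within bounded distance of $Ao$.
\end{proof}

\section{Counters}\label{sec_count}

We associate a finitely presented monoid $M$ to the words $u,v$. It also depends on integers $B,N\ge2$, which will be chosen in Section \ref{sec_constr}.

Let $\Delta$ consist of the generators of $\cals$, a blank $\square$, and a symbol $\vdash$. A \emph{cell} is a pair $(t,d)$ with $t\in\Delta$ and $d\in\{0,\dots,B\}$. A word of cells is written $[\tau;\delta]$, where $\tau$ is a word over $\Delta$ and $\delta$ is a string of digits of the same length. Let $z=(\square,0)$.

The generating set $\Sigma$ of $M$ consists of the cells and three letters $a,b,\$$. The relations are the following, for all $t,t'\in\Delta$, all digits $d<B$, and all strings $\delta$ of the appropriate length.
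\begin{enumerate}
\item[(R1)] $[\tau;\delta]=[\tau';\delta]$, where $(\tau,\tau')$ is either $(\square t,t\square)$, or a defining relation of $\cals$ with its shorter side padded by blanks.
\item[(R2)] $(t,d)(t',B)=(t,d+1)(t',0)$.
\item[(R3)] $a\,(t,B)=b\,(t,0)$.
\item[(R4)] $aa=za$.
\item[(R5)] $[\square^{|u|+1};\delta]\,aa=[{\vdash}u;\delta]\,\$a$.
\item[(R6)] $[{\vdash}v;\delta d]\,\$a=[\square^{|v|+1};\delta(d+1)]\,aa$.
\item[(R7)] $b^N=a^{N+1}$.
\end{enumerate}

\begin{lem}\label{lem_grow}
If $u=v$ in $\cals$, there is $L_0$ such that all the words $a^L$ with $L\ge L_0$ are equal in $M$.
\end{lem}

\begin{proof}
Choose $k$ larger than the length of every word in some derivation of $u=v$. By (R1), the words $[\square\cdots\square{\vdash}u;\delta]$ and $[\square\cdots\square{\vdash}v;\delta]$ of length $k$ are equal. Using (R5) and (R6), we may therefore increase the last digit of $[\square^k;\delta]aa$ by one, provided that it is less than $B$.

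Start from $\delta=0\cdots0$ and do this $B^k$ times, propagating carries by (R2). We reach $\delta=B0\cdots0$. With (R4) and (R3), this gives
\[
a^{k+3}=az^kaa=a[\square^k;B0\cdots0]aa=bz^kaa=ba^{k+2}.
\]
Hence $a^{N+k+2}=b^Na^{k+2}=a^{N+k+3}$.
\end{proof}

We now define an invariant for the opposite case. A word over $\Delta$ is \emph{accepting} if it contains $\vdash$, and the part following the last $\vdash$ becomes equal to $v$ in $\cals$ when blanks are deleted.

An occurrence of $a$ or $b$ in a word $w$ over $\Sigma$ is a \emph{marker}. Its \emph{counter} is the longest word of cells $[\tau;d_1\cdots d_k]$ immediately following it; possibly $k=0$. Its \emph{value} is
\[
\sum_{i=1}^kd_iB^{-i}+\chi B^{-k},
\]
where $\chi=1$ if $\tau$ is accepting and the counter is followed by $\$$, and $\chi=0$ otherwise. Let $\Phi(w)$ be the number of letters $b$ in $w$ plus the sum of the values of all markers.

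\begin{lem}\label{lem_inv}
If $u\ne v$ in $\cals$, then $|w|+\Phi(w)/N$ only depends on the image of $w$ in $M$.
\end{lem}

\begin{proof}
Apply one relation, from left to right, inside a word. The only values that can change are those of the markers in the relation, and that of the \emph{preceding marker}, meaning a marker on its left which is separated from it by cells only.

Relation (R1) affects neither digits nor acceptance, and (R2) preserves $\sum d_iB^{-i}$. In (R3), one value drops by 1 and one letter $b$ appears. In (R4), a marker of value 0 disappears; the counter of the preceding marker acquires a last digit 0, and is still followed by $a$.

In (R5) and (R6), the marker which disappears or appears has value 0. For the preceding marker, $\chi$ vanishes on both sides of (R5), because $u\ne v$. In (R6), its $\chi$ goes from 1 to 0 while its last digit increases by 1.

Thus (R1)--(R6) preserve both $\Phi$ and length. Finally, (R7) decreases $\Phi$ by $N$ and increases length by 1.
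\end{proof}

Note that $\Phi(w)$ is the sum of $c(w')$ over all occurrences of non-empty subwords $w'$ in $w$, where $c$ is defined as follows. We put $c(b)=1$, and for $x\in\{a,b\}$ and $k\ge1$
\[
c\bigl(x[\tau;d_1\cdots d_k]\bigr)=d_kB^{-k},\qquad
c\bigl(x[\tau;d_1\cdots d_k]\$\bigr)=B^{-k}\ \text{ if $\tau$ is accepting}.
\]
On all other words $c$ vanishes. Whatever $u$ and $v$ are, we have
\begin{equation}\label{eq_decay}
0\le c(w')\le B^{2-|w'|}.
\end{equation}

\section{Programs}\label{sec_prog}

\subsection{Gates and adders}

We view a finite or infinite word over $\FF^d$ as a tuple $(y_1,\dots,y_d)$ of $\FF$-valued functions of the position $n=0,1,\dots$. On such functions we have the operators
\[
(Jf)(n)=\sum_{i<n}f(i),\qquad (Sf)(n)=f(n-1),\quad (Sf)(0)=0.
\]
Given a function $f$, let $\tau_j(f)$ be the transformation which adds $f$ to $y_j$. Given a linear operator $A$ and $j\ne k$, let $E_{jk}(A)$ add $Ay_k$ to $y_j$. We identify a function with the operator of multiplication by it. For $\{j,k,l\}=\{1,2,3\}$, let $C_j$ add $y_ky_l$ to $y_j$. All these transformations have trivial square, and one checks directly that
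\begin{equation}\label{eq_comm}
\begin{gathered}
\tau_j(f)\tau_j(f')=\tau_j(f+f'),\qquad E_{jk}(A)E_{jk}(A')=E_{jk}(A+A'),\\
\bigl(E_{jk}(A)\tau_k(f)\bigr)^2=\tau_j(Af),\qquad
\bigl(E_{jl}(A)E_{lk}(A')\bigr)^2=E_{jk}(AA'),\\
\bigl(C_j\tau_l(f)\bigr)^2=E_{jk}(f).
\end{gathered}
\end{equation}

A \emph{gate} is a permutation of $\FF^d$, applied to every letter. An \emph{adder} is a transformation $E_{jk}(J)$. We write $p=E_{21}(J)$. A finite word is \emph{even} if the first coordinates of its letters add up to 0.

\begin{lem}\label{lem_colour}
\begin{enumerate}
\item Any finite word over $\FF^2$ can be taken to any other word of the same length by a product of gates and copies of $p$.
\item Let $w$ be a word over $\FF^d$, with $d\ge2$, whose length is a power of 2. Some positive power of $w$ can be taken to the zero word by a sequence of gates and of applications of $p$ to even words.
\end{enumerate}
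\end{lem}

\begin{proof}
Let $f_i=J^i1$, so that $f_i(n)=\binom ni \bmod 2$. The transformation $\tau_j(f_0)$ and the permutations of coordinates are gates, and $\tau_2(f_{i+1})=(p\,\tau_1(f_i))^2$. Hence $\tau_j(f)$ is a product of gates and copies of $p$ whenever $f$ is in the span of the $f_i$. By triangularity, $f_0,\dots,f_{n-1}$ restrict to a basis of the functions on $\{0,\dots,n-1\}$. This proves 1.

If $n$ is a power of 2, these $n$ functions are $n$-periodic, so they span the $n$-periodic functions. Some product of gates and copies of $p$ therefore takes $www\cdots$ to zero. Now the square of any word $w_0$ is even, and $p(w_0^{2i})=p(w_0^2)^i$. If $p$ occurs $k$ times in the product, then $w^{2^k}$ is as required in 2.
\end{proof}

\subsection{Substitutions}

\begin{dfn}
A \emph{substitution} $\zeta$ is an $m$-tuple of positive words $\zeta_i$ in variables $X_1,\dots,X_m$, all of the same length, such that $\zeta_i$ begins and ends with $X_i$.
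\end{dfn}

If $\bp$ is an $m$-tuple of elements of a group, we write $\bp\cdot\zeta=(\zeta_i(\bp))_i$. Successive substitutions are applied from left to right.

By the time hierarchy theorem, there is a non-elementary language $\call$ which is decided by a one-tape Turing machine within $\tow(n+n_0)$ steps on inputs of length $n$, for some constant $n_0$. We fix such a machine. We may assume that it only uses squares with non-negative index, and that it finishes on square 0 and then stays idle.

Encode the content of a square, including the state if the head is there, by an element of $\FF^s$. We arrange that an empty square has code 0, and that the first coordinate is 1 exactly when the square carries the head in the accepting state.

\begin{lem}\label{lem_sim}
There exist an integer $m$, an $m$-tuple $\bp_0$ of gates and adders over $\FF^3$, and substitutions $\psi$, $\varphi$ and $\lambda_\sigma$ (for $\sigma\in\FF^s$), with the following property. Let $\sigma_0\cdots\sigma_n00\cdots$ be the initial configuration for an input of length $n$, and let $T\ge\tow(n+n_0)$. Then the first entry of
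\[
\bp_0\cdot\psi^T\lambda_{\sigma_n}\cdots\lambda_{\sigma_0}\varphi^T
\]
acts on words of length $T+1$ as $\tau_1(f)$, where $f(T)=1$ if and only if the input belongs to $\call$.
\end{lem}

\begin{proof}
Let $\mathbf f_t(i)\in\FF^s$ be the content of square $i-t$ at time $t$. The new content of a square is determined by its old content and those of its two neighbours. So
\[
\mathbf f_{t+1}=R(S^2\mathbf f_t,S\mathbf f_t,\mathbf f_t)
\]
for a fixed map $R:(\FF^s)^3\to\FF^s$, applied at each position. Like any such map, $R$ is polynomial. The input is accepted if and only if the first coordinate of $\mathbf f_T(T)$ is 1.

Let $V$ be the space of functions $\{0,\dots,T\}\to\FF$. Given an operator $A$ on $V$ and $\mathbf f=(f^1,\dots,f^s)\in V^s$, let $\bp(A,\mathbf f)$ be the list of the transformations
\[
\tau_j(f^\nu),\quad E_{jk}(A),\quad E_{jk}(J),\quad\tau_j(1),\quad C_j,\quad\mathrm{id}
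\qquad(j,k\le3,\ j\ne k,\ \nu\le s),
\]
in a fixed order beginning with $\tau_1(f^1)$. The list $\bp_0=\bp(0,0)$ consists of gates and adders. Consider the operations
\begin{align*}
\psi&:(A,\mathbf f)\mapsto(J+JA,\ \mathbf f),\\
\lambda_\sigma&:(A,\mathbf f)\mapsto(A,\ A\mathbf f+(1+A1)\sigma),\\
\varphi&:(A,\mathbf f)\mapsto(A,\ R(A^2\mathbf f,A\mathbf f,\mathbf f)).
\end{align*}
They only involve sums, products of functions or operators, and applications of $A$. By \eqref{eq_comm}, the $i$-th entry of the new list is in each case a positive word $W_i$ in the entries of the old list, independent of $T$, $A$ and $\mathbf f$. Replace $W_i$ by $X_i^2W_iX_i^2$, and equalize lengths by inserting copies of the variable corresponding to $\mathrm{id}$. This does not change the values, and makes the three operations into substitutions.

On $V$ we have $J=S(1+S)\m$ and $J^{T+1}=0$. So $\psi^T$ takes $A=0$ to
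\[
J+J^2+\dots+J^T=J(1+J)\m=S.
\]
Since $1+S1$ is the indicator function of position 0, the $\lambda_{\sigma_i}$ then take $\mathbf f=0$ to the restriction of $\mathbf f_0$. Finally $\varphi^T$ produces the restriction of $\mathbf f_T$.
\end{proof}

We denote by $\calz$ the finite set consisting of $\psi$, $\varphi$, the $\lambda_\sigma$, and the \emph{doubling} substitution $\mu=(X_1^2,\dots,X_m^2)$.

\section{The main construction}\label{sec_constr}

\subsection{The group $K$}

Fix $d$ with $2^{d-2}>2m$. Let $\Omega=\FF^d$, let $\Omega_0$ be the span of $e_1,e_2$, and let $F=F(\Sigma\times\Omega)$. The two components of a generator are its \emph{label} and its \emph{colour}. We identify $\Sigma$ with the generators of colour 0. If $w$ is a word over $\Sigma$, we denote by $w^*$ the word with the same labels and all colours equal to $e_1$.

Choose $2m$ distinct non-zero colours $\alpha_i,\beta_i$ whose first two coordinates vanish, and define the \emph{brackets} $l_i=(a,\alpha_i)$ and $r_i=(a,\beta_i)$, for $1\le i\le m$.

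The rank $r=2^d(|\Delta|(B+1)+3)$ of $F$ is linear in $B$, so we may fix $B$ with $3\sqrt{2r}<B$. We then fix $N$ so large that $\eps=(\log2)/N$ is at most the constant $\eps_0$ given by Proposition \ref{prop_ker} for $C=B^2$ and $\rho=1/B$. These choices do not depend on $u,v$.

Two immersions of a finite pointed graph into the rose with fundamental group $F$ determine an isomorphism between two subgroups of $F$. We describe an immersion by the generators read along the directed edges. Let $\Theta$ consist of the following isomorphisms and their inverses.
\begin{enumerate}
\item[(a)] For each permutation of $\Omega$, including the identity, the automorphism of $F$ which applies it to colours.

\item[(b)] Take the graph with vertex set $\FF$, based at 0, with an edge from $s$ to $s+\omega_1$ for each vertex $s$ and each generator $(\sigma,\omega)$. This edge reads $(\sigma,\omega)$ under the first immersion and $(\sigma,\omega+se_2)$ under the second. The resulting isomorphism is defined on every positive word whose colours form an even word, and it acts on these colours as $p$.

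\item[(c)] For each relation $w=w'$ of $M$, the isomorphism from $\langle\Sigma,l_i,r_i,w^*\rangle$ to $\langle\Sigma,l_i,r_i,w'^*\rangle$ which fixes $\Sigma$ and all brackets, and sends $w^*$ to $w'^*$. Here the graph is a rose with one petal for each listed generator.

\item[(d)] For each $\zeta\in\calz$, with words of length $\ell$, take a wedge of $m$ directed cycles of length $2\ell$. On each cycle attach a loop at the vertices numbered $1,3,\dots,2\ell-1$, the base point being numbered 0. All these loops read $a$. If $\zeta_i=X_{j_1}\cdots X_{j_\ell}$, the $i$-th cycle reads
\[
l_i(a^*)^{2\ell-2}r_i\qquad\text{and}\qquad l_{j_1}r_{j_1}\cdots l_{j_\ell}r_{j_\ell}
\]
under the two maps. They are immersions, the second one because $j_1=j_\ell=i$.
\end{enumerate}
Writing $A_\theta$ for the domain of $\theta$, we define
\[
K=\bigl\langle F,\ t_\theta\ (\theta\in\Theta)\ \bigm|\ t_\theta ht_\theta\m=\theta(h)\text{ for }h\in A_\theta\bigr\rangle.
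\]
The $t_\theta$ freely generate a subgroup $F(\Theta)$ of $K$.

\subsection{The group $\Gamma$}

Choose $d'\ge3$ with $2^{d'}\ge|\Theta|$, and let $\Xi=\{\circ,\bullet\}\times\FF^{d'}$. We again speak of labels and colours. Consider two kinds of automata over $\Xi$, which write one letter for each letter read.
\begin{itemize}
\item A permutation of $\Xi$ which preserves labels is an automaton with one state.
\item For distinct $j,k\le3$, there is an automaton with states $s\in\FF$. In state $s$, it adds $se_j$ to the colour $\omega$ of the letter read. It then moves to state $s+\omega_k$ if the label is $\circ$, and stays in state $s$ if the label is $\bullet$.
\end{itemize}
On words whose labels are $\circ\cdots\circ$ or $\circ\cdots\circ\bullet$, state 0 of the second automaton acts as the adder $E_{jk}(J)$.

Let $Q$ be the disjoint union of the state sets of all these automata, together with extra copies providing a set
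\[
Q_0=\{a,l_1,\dots,l_m,r_1,\dots,r_m\}
\]
of distinct states such that $a$ and the $r_i$ act as the identity, and $l_i$ acts as the $i$-th entry of $\bp_0$ on the first three coordinates. Define
\[
\Gamma=\langle\,\Xi\cup Q\mid qz=z'q'\text{ whenever state $q$ reads $z$, writes $z'$ and moves to }q'\,\rangle.
\]

In each relation, either one of $q,q'$ together with either one of $z,z'$ determines the other two. The link of the vertex of the presentation complex is therefore complete bipartite, and its universal cover is the product $T_\Xi\times T_Q$ of the Cayley trees of $F(\Xi)$ and $F(Q)$ (see \cite{BM,GM}). The group $\Gamma$ preserves the factors and acts simply transitively on vertices. Its subgroup $F(\Xi)$ acts in the usual way on $T_\Xi$ and fixes the base vertex of $T_Q$, and symmetrically for $F(Q)$.

A positive word $W$ over $Q$ acts on positive words $w$ over $\Xi$, by composing the actions of its letters. In $\Gamma$ we have $Ww=W(w)W'$, where $W'$ is the word of final states.

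\subsection{The group $G_{u,v}$}

Consider the letters $x=(\circ,0)$, $y=(\bullet,0)$ and $y'=(\bullet,e_2)$ of $\Xi$.

\begin{dfn}
The group $G_{u,v}$ is the fundamental group of the graph of groups with vertex groups $K$ and $\Gamma$, and three edges joining them:
\begin{enumerate}
\item[(E1)] the first identifies the generators $a,l_i,r_i$ of $F$ with the states of the same names;
\item[(E2)] the second identifies the $t_\theta$ with distinct letters of $\Xi$ labelled $\circ$;
\item[(E3)] the third identifies $a\in K$ with $x\in\Gamma$.
\end{enumerate}
We take (E1) as maximal tree, and we put $g=y'y\m$.
\end{dfn}

Thus (E1) gives equalities in $G_{u,v}$, while (E2) and (E3) give conjugacies. The edge groups are $F(Q_0)$, $F(\Theta)$ and $\mathbb Z$. Since $K$ and $\Gamma$ are 2-dimensional, so is $G_{u,v}$. A finite presentation is computable from $u,v$, and $g$ is a non-trivial element of $F(\Xi)\subset G_{u,v}$.

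\section{The two cases}\label{sec_dich}

\subsection{Non-positive curvature when $u\ne v$}

\begin{proof}[Proof of Assertion 1 of Theorem \ref{thm_dich}]
Define a weight on $F$ as follows. On a positive word, apply the function $c$ of Section \ref{sec_count} to its labels. Extend by $c(h\m)=c(h)$, and let $c$ vanish on all other reduced words. By \eqref{eq_decay} this weight has type $(B^2,1/B)$, so Proposition \ref{prop_ker} applies to the kernel
\[
\kappa(1,h)=2^{|h|+P(h)/N}.
\]
Here $P(h)$ is the sum of the values of $\Phi$ on the labels of the maximal positive subwords of $h$ and of $h\m$.

Every $\theta\in\Theta$ preserves $\kappa$. Indeed, the isomorphisms of types (a), (b) and (d) change neither the labels nor the signs of the letters of a reduced word. For type (c), reduced words in the given generators are reduced in $F$, before and after applying $\theta$. The labels of each maximal positive or negative subword are rewritten by a relation of $M$, and Lemma \ref{lem_inv} applies.

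By Propositions \ref{prop_ker} and \ref{prop_glue}, the group $K$ acts geometrically on a CAT(0) space $Y_K$, with vertex space $X_F$ and edge pieces $X_{A_\theta}\times[0,\log2]$. The gluing maps preserve base points, so a segment $\{o\}\times[0,\log2]$ joins $o$ to $t_\theta o$. The $F(\Theta)$-translates of these segments form a Cayley tree of $F(\Theta)$. It projects isometrically to the Bass-Serre tree, hence is isometrically embedded in $Y_K$.

Next, apply Proposition \ref{prop_ker} to $F(Q)$ with the zero weight, and give the edges of $T_\Xi$ length $\log2$. By Assertion 3 of that proposition, $\Gamma$ acts on
\[
Y_\Gamma=T_\Xi\times X_{F(Q)}.
\]
The action is geometric, because the vertex set of $T_\Xi\times T_Q$ embeds equivariantly as a locally finite cobounded subset.

It remains to realize the three edges. On $F(Q_0)$ both kernels equal $2^{|h|}$, since the elements of $Q_0$ all have label $a$ in $F$. So $X_{F(Q_0)}$ embeds equivariantly and isometrically in $X_F$ and in $\{1\}\times X_{F(Q)}$. For (E2), we identify the Cayley tree of $F(\Theta)$ found above with a subtree of $T_\Xi\times\{o\}$. For (E3), the formula $\cosh d(o,a^no)=2^n$ shows that $a$ has an axis in $X_F$, with translation length $\log 2$. We identify it with the axis of $x$ in $T_\Xi\times\{o\}$. Proposition \ref{prop_glue} now shows that $G_{u,v}$ is CAT(0).
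\end{proof}

\subsection{Distortion when $u=v$}

In the rest of this section $u=v$ in $\cals$. With $L_0$ as in Lemma \ref{lem_grow}, choose $L\ge L_0$ such that $L+2$ is a power of 2. Let $U_i=l_ia^Lr_i$ and $\mathbf U=(U_1,\dots,U_m)$.

\begin{lem}\label{lem_subst}
For each $\zeta\in\calz$ there is a positive word $h_\zeta$ in the $t_\theta$, whose length is a power of 2, such that $h_\zeta U_ih_\zeta\m=\zeta_i(\mathbf U)$ for all $i$.
\end{lem}

\begin{proof}
Consider positive words $w,w'$ in $F$ with all colours in $\Omega_0$. Write $w\approx w'$ if a single composition of elements of $\Theta$ takes $l_iwr_i$ to $l_iw'r_i$ for every $i$. This is an equivalence relation.

We claim that $w\approx w'$ if $w$ and $w'$ have the same labels. The first two coordinates of the colours of $l_iwr_i$ do not depend on $i$. By Lemma \ref{lem_colour}, they can be changed into those of $l_iw'r_i$ by copies of $p$ and gates acting on these two coordinates. To realize $p$ by the isomorphism (b), we must first make the word even.

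For $\omega\in\Omega_0$, consider the gate which adds $\omega$ to the colours in $\bigcup_i(\beta_i+\Omega_0)$ and fixes all others. It only affects the last letter of our words. Before each application of $p$, we use such a gate to make all $m$ words even. This has no later effect on the other letters, because the effect of $p$ on a letter only depends on the letters before it. A final gate of the same kind restores the last letter. This proves the claim.

Using the claim and the isomorphisms (c), we see that $w\approx w'$ whenever their labels are equal in $M$. By Lemma \ref{lem_grow},
\[
a^L\approx a^L(a^*a^*a^L)^{\ell-1},
\]
where $\ell$ is the length of the words $\zeta_i$. The isomorphism (d) associated to $\zeta$ sends $l_ia^L(a^*a^*a^L)^{\ell-1}r_i$ to $\zeta_i(\mathbf U)$. This gives a positive word $h_\zeta$ as required, whose length we adjust using the stable letter of the identity automorphism.
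\end{proof}

The next lemma exhibits the same kind of distortion as in the Baumslag-Gersten group \cite{Ger}.

\begin{lem}\label{lem_short}
There are integers $T_k\ge\tow(k)$ such that, for $h=x$ and for $h=h_\zeta$, one can compute in time $2^{O(k)}$ a word in the generators of $G_{u,v}$ which represents $h^{T_k}$.
\end{lem}

\begin{proof}
By Assertion 2 of Lemma \ref{lem_colour}, applied in $K$, a positive power of $U_1$ is conjugate to a positive power of $a$. By (E2), each $h_\zeta$ is conjugate to a positive word over $\Xi$ with all labels $\circ$. The same assertion, applied in $\Gamma$, shows that a positive power of $h_\zeta$ is conjugate to a positive power of $x$. Finally, $x$ is conjugate to $a$ by (E3).

There is therefore an integer $q\ge1$ such that each of the finitely many elements $h$ in the statement satisfies $h^q=c_hU_1^{q_h}c_h\m$, for some $c_h\in G_{u,v}$ and $q_h\ge1$. Put $T_0=1$ and $T_{k+1}=q\,2^{T_k}$. Since $h_\mu U_1h_\mu\m=U_1^2$, we have
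\[
h^{T_{k+1}}=c_h\,h_\mu^{T_k}\,U_1^{q_h}\,h_\mu^{-T_k}\,c_h\m.
\]
This holds in particular for $h=h_\mu$, so it defines recursively words of length $O(2^k)$.
\end{proof}

\subsection{The word problem in quotients}

\begin{proof}[Proof of Assertion 2 of Theorem \ref{thm_dich}]
Consider an input of length $n$, with initial configuration $\sigma_0\cdots\sigma_n00\cdots$. Let $T=T_{n+n_0}$, and put
\[
h=h_\psi^T\,h_{\lambda_{\sigma_n}}\cdots h_{\lambda_{\sigma_0}}\,h_\varphi^T,\qquad W=hU_1h\m.
\]
By Lemma \ref{lem_subst}, $W$ is the first entry of $\mathbf U\cdot\psi^T\lambda_{\sigma_n}\cdots\lambda_{\sigma_0}\varphi^T$. In particular it equals a positive word over $Q_0$, which we view in $\Gamma$.

Consider words over $\Xi$ with labels $\circ^T\bullet$. On these words, $U_i$ acts as the $i$-th entry of $\bp_0$. So $W$ acts as the transformation $\tau_1(f)$ of Lemma \ref{lem_sim}. Let $\gamma\in Q$ be the permutation which fixes the letters labelled $\circ$ and sends $(\bullet,\omega)$ to $(\bullet,\omega+\omega_1e_2)$. Then $Z=(\gamma W)^2$ fixes the first $T$ letters, and adds $f(T)e_2$ to the colour of the last one.

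Let $\bar y=y'$ if the input belongs to $\call$, and $\bar y=y$ otherwise. Reading a letter labelled $\bullet$ never changes a state, so there is a word $Z'$ over $Q$ with
\[
Zx^T=x^TZ',\qquad Z'y=\bar yZ'.
\]
Setting $D=x^Tyx^{-T}$, we obtain
\[
ZDZ\m D\m=x^T\,\bar yy\m\,x^{-T}.
\]
This commutator is conjugate to $g$ if the input belongs to $\call$, and is trivial otherwise. By Lemma \ref{lem_short}, a word representing it can be computed in time $2^{O(n)}$.

A homomorphism from $G_{u,v}$ to a finitely generated group $H$ which does not kill $g$ thus reduces $\call$ to the word problem of $H$ in exponential time. Since $\call$ is not elementary, neither is this word problem.
\end{proof}

\section{Groups with no tame images}\label{sec_final}

\begin{prop}\label{prop_one}
Given a tame family $(H_i)$, there are a 2-dimensional CAT(0) group $G$ and an element $g\ne1$ of $G$ which is killed by every homomorphism $G\to H_i$.
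\end{prop}

\begin{proof}
Let $\mathcal E$ be the set of pairs $(u,v)$ such that some homomorphism from $G_{u,v}$ to some $H_i$ does not kill $g$. It is recursively enumerable: one tries every $i$ and every assignment of words to the generators, and tests the images of the relators and of $g$.

By Assertion 2 of Theorem \ref{thm_dich}, $\mathcal E$ is contained in the set of pairs with $u\ne v$ in $\cals$. The latter set is not recursively enumerable, since its complement is and $\cals$ has unsolvable word problem. So some pair with $u\ne v$ lies outside $\mathcal E$. The corresponding group $G_{u,v}$ is CAT(0) by Assertion 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_tame}]
The wreath products $H_i^n\rtimes\Sym(n)$, for all $i$ and $n$, again form a tame family. Apply Proposition \ref{prop_one} to this family. We shall embed two copies of $G$ in a CAT(0) group in which the two copies of $g$ normally generate a subgroup of finite index.

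Since $G$ is torsion-free, it is the fundamental group of a compact non-positively curved space $Y$. Represent $g$, and non-trivial generators of $G$, by geodesic loops $\gamma$ and $\gamma_1,\dots,\gamma_k$ at a base point. Let $Z$ be the wedge of $Y$ with three circles $s_1,s_2,s_3$ of length 1. The loops
\[
s_1,\quad s_1s_2s_1,\quad s_1s_3s_1,\quad s_1\gamma_js_1\quad(1\le j\le k)
\]
generate $\pi_1(Z)$. Let $\mathcal W$ consist of these loops and their pairwise products. For $w\in\mathcal W$, the loops
\[
w^-=w\,\gamma\,w\m\,s_2\gamma s_2\m,\qquad w^+=w\,\gamma\,w\,s_2\gamma s_2\m
\]
have the same length. Like $w$, they are locally geodesic paths.

Let $\Lambda$ be a metric graph consisting of a segment with circles attached at distinct integer points, two circles for each $w\in\mathcal W$, of the same lengths as $w$ and $w^\pm$. Define $f^\pm:\Lambda\to Z$ by wrapping the segment around $s_3$ and sending these two circles to $w$ and $w^\pm$. At each branch point of $\Lambda$, distinct directions go to distinct directions of the rose $s_1\vee s_2\vee s_3$. So $f^+$ and $f^-$ are local isometries, and they lift to isometric embeddings of universal covers \cite[II.4.14]{BH}. By Proposition \ref{prop_glue}, the amalgam
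\[
\hat G=\pi_1(Z)*_{\pi_1(\Lambda)}\pi_1(Z)
\]
defined by $f^-$ and $f^+$ is CAT(0). It is also 2-dimensional.

Let $G_0$ be the normal closure in $\hat G$ of the two copies of $g$. In $\hat G/G_0$, the two copies of each $w\in\mathcal W$ agree, and the relation $w^-=w^+$ becomes $w^2=1$. So $\hat G/G_0$ is generated by finitely many commuting elements of order at most 2, and has finite order $n$. Hence $G_0$ is an infinite 2-dimensional CAT(0) group.

A homomorphism $f:G_0\to H_i$ induces a homomorphism $\hat f:\hat G\to H_i^n\rtimes\Sym(n)$. It sends an element of $G_0$ to the tuple of the images under $f$ of its conjugates by coset representatives. By the choice of $G$, the map $\hat f$ kills both copies of $g$, hence all of $G_0$. Therefore $f$ is trivial, and $G_0$ is the required group.
\end{proof}

\end{document}
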